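\documentclass[12pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks[4]

\newcommand{\MZ}{\mathbb{Z}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\MQ}{\mathbb{Q}}
\newcommand{\MP}{\mathbf{P}}
\newcommand{\ME}{\mathbf{E}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\Ra}{\Rightarrow}
\newcommand{\ol}{\overline}
\newcommand{\md}{\mathrm{d}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
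\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{asmp}{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\newtheorem{exm}{Example}

\begin{document}

\title[Competing Brownian Particles and the Directed Landscape]{Competing Brownian Particles with Rank-Dependent Diffusions and Collisions Converge to the Directed Landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Competing Brownian particles, asymmetric collisions, skew-symmetry, stochastic domination, KPZ universality, KPZ fixed point, directed landscape}

\subjclass[2020]{Primary 60K35, secondary 60J60, 60J55, 60B20, 60E15}

\begin{abstract}
We study two-sided infinite systems of ranked Brownian particles whose diffusion coefficients and collision rules depend on the rank and satisfy the skew-symmetry condition. We prove that every such system with bounded coefficients and nonzero asymmetry belongs to the Kardar--Parisi--Zhang universality class. It converges to the directed landscape and, from general initial conditions, to the KPZ fixed point. The diffusion coefficients need not be periodic, ergodic, or close to a constant, and they affect the limit only through a single asymmetry parameter. The main tool is a comparison theorem which places the system between two systems with constant coefficients. It also gives explicit two-sided bounds, for each rank and time, in terms of the largest eigenvalue of the Gaussian unitary ensemble.
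\end{abstract}

\maketitle

\section{Introduction}

\subsection{Definitions}
Consider infinitely many ordered particles on the real line:
$$
\ldots \le Y_{-1}(t) \le Y_0(t) \le Y_1(t) \le \ldots
$$
Away from its neighbors, each particle is a Brownian motion whose diffusion coefficient depends on its rank. When two neighbors meet, they are pushed apart, and they share the push in a proportion which also depends on their ranks. Our goal is to find the large-scale fluctuations of such systems.

Fix numbers $\si_k > 0$ and $q_k^{\pm} \in (0,1)$ with $q^+_{k+1} + q^-_k = 1$, and independent standard Brownian motions $B_k$, $k \in \MZ$.

\begin{defn}
Let $I \subseteq \MZ$ be an interval, finite or infinite. Continuous adapted processes $Y_k$, $k \in I$, form a {\it system of competing Brownian particles with asymmetric collisions}, started from $y = (y_k)$, if they are ordered and
\begin{equation}
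\label{eq:def}
Y_k(t) = y_k + \si_kB_k(t) + q_k^+L_{(k-1,k)}(t) - q_k^-L_{(k,k+1)}(t),\quad k \in I.
\end{equation}
Here $L_{(k,k+1)}$ is continuous and nondecreasing, starts from zero, and grows only when $Y_k = Y_{k+1}$. It vanishes unless both $k$ and $k+1$ belong to $I$. The differences $Y_{k+1} - Y_k$ are called {\it gaps}.
\end{defn}

A drift common to all particles would only shift the picture, so we omit it. The {\it skew-symmetry condition} is
\begin{equation}
\label{eq:skew}
\left(q^-_{k-1} + q^+_{k+1}\right)\si_k^2 = q_k^-\si_{k+1}^2 + q_k^+\si_{k-1}^2,\quad k \in \MZ.
\end{equation}
This is the condition under which stationary gap distributions of finite systems are products of exponentials \cite{HW, KPS}. It says exactly that the {\it asymmetry}
$$
\gamma := q^+_{k+1}\si_k^2 - q_k^-\si_{k+1}^2
$$
does not depend on $k$. The following assumption is in force throughout.

\begin{asmp}
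Condition~\eqref{eq:skew} holds, $\gamma \ne 0$, and $\sup_k\si_k < \infty$.
\end{asmp}

Replacing $Y_k$ by $-Y_{-k}$ changes the sign of $\gamma$, and a linear time change multiplies it by a positive constant. {\it We therefore normalize $\gamma = 1$.} Let
$$
a_k := \frac{\si_k^2+1}2,\quad b_k := \frac{\si_k^2-1}2,\quad \ol b := \sup_k b_k,\quad \rho := \frac{\ol b}{1 + \ol b}.
$$
Then $q_k^- = b_k/(a_{k+1} + b_k)$. With $\ell_k := L_{(k,k+1)}/(a_{k+1}+b_k)$, equation~\eqref{eq:def} becomes
\begin{equation}
\label{eq:main}
Y_k(t) = y_k + \si_kB_k(t) + a_k\ell_{k-1}(t) - b_k\ell_k(t),\qquad a_k = 1 + b_k,\quad \si_k^2 = 1 + 2b_k.
\end{equation}
Thus our systems are indexed by arbitrary bounded sequences $b = (b_k)$ of positive numbers.

The limiting case $b \equiv 0$ is called {\it totally asymmetric}. We use it as a reference system and mark it by the superscript $\circ$. If it has a bottom particle, the one-dimensional reflection formula gives
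\begin{equation}
\label{eq:LPP}
Y^{\circ}_j(t) = \max_{i \le j}\Bigl(y_i + \max_{0 = t_{i-1} \le t_i \le \ldots \le t_j = t}\ \sum_{k=i}^j\bigl(B_k(t_k) - B_k(t_{k-1})\bigr)\Bigr).
\end{equation}

\subsection{Notation}
We write $\Ra$ for weak convergence and $\mathrm{Exp}(\la)$ for the exponential law with rate $\la$. Vectors are ordered coordinatewise. A {\it test function} is a bounded, continuous, nonnegative, nondecreasing function of finitely many coordinates. We write $\xi \preceq \xi'$ if $\ME G(\xi) \le \ME G(\xi')$ for all test functions $G$. For vectors with countably many coordinates, this is equivalent to the existence of a coupling with $\xi \le \xi'$, see \cite{KKO}. For $f : \BR \to \BR$, let
$$
\|f\| := \sup_{x \in \BR}\frac{|f(x)|}{1 + |x|}.
$$
By $\CB$ we denote a two-sided Brownian motion with $\CB(0) = 0$ and $\ME\CB(x)^2 = 2|x|$.

The {\it directed landscape} \cite{DOV} is a random continuous function $\CL(u,s;x,t)$ of $u, x \in \BR$ and $s < t$. Its law is translation invariant, its increments over disjoint time intervals are independent, and
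$$
\CL(u,s;x,t) = \max_{v \in \BR}\bigl(\CL(u,s;v,r) + \CL(v,r;x,t)\bigr),\quad s < r < t.
$$
The variable $\CL(u,s;x,t)$ has the law of $(t-s)^{1/3}\chi_2 - (x-u)^2/(t-s)$, where $\chi_2$ has the GUE Tracy--Widom distribution. The function $u \mapsto \CL(u,0;x,t)$ decays parabolically, and has the same law as $u \mapsto \CL(0,0;x-u,t)$. The {\it KPZ fixed point} \cite{MQR, NQR} started from $f : \BR \to [-\infty, \infty)$ is
$$
\fh_tf(x) := \sup_{u \in \BR}\bigl(f(u) + \CL(u,0;x,t)\bigr).
$$
Random initial conditions are always independent of the subsequent evolution.

\subsection{Comparison with known results}

\subsubsection{Symmetric collisions} Two-sided systems with $q_k^{\pm} = 1/2$ were studied by Sarantsev \cite{Sar2}, who constructed them and found families of stationary gap distributions. That article describes asymmetric collisions as a generalization, but does not treat them. For unit diffusions and zero drifts, symmetric collisions give $\gamma = 0$. In that case, starting from a Poisson process, a ranked particle has Gaussian fluctuations of order $t^{1/4}$, as shown by Harris \cite{Harris}.

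\subsubsection{Totally asymmetric collisions} Formula~\eqref{eq:LPP} is Brownian last passage percolation, which is exactly solvable \cite{Bar, GTW, WFS}. Nica, Quastel and Remenik \cite{NQR} proved that it converges to the KPZ fixed point. Dauvergne, Ortmann and Vir\'ag \cite{DOV} constructed the directed landscape as its limit.

\subsubsection{Constant coefficients} For $\si_k \equiv 1$ and $q_k^+ \equiv p$, Sasamoto and Spohn \cite{SS} derived a Fredholm determinant for half-Poisson initial conditions. Formal asymptotics of this determinant led them to place the model in the KPZ class. Banerjee, Budhiraja and Rudzis \cite{BBR2} recently proved that the two-sided system in equilibrium converges to the KPZ equation when $p \to 1/2$ at a suitable rate. Convergence to the KPZ fixed point for a fixed $p \notin \{0, 1/2, 1\}$ appears to have remained open. For the lattice analogue, the asymmetric simple exclusion process (ASEP), it was proved by Aggarwal, Corwin and Hegde \cite{ACH1, ACH2}, using the Yang--Baxter equation.

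\subsubsection{Rank-dependent coefficients} When the $\si_k$ vary, we know of no exact formula for the law of $Y(t)$, and there is no analogue of~\eqref{eq:LPP}. The convergence theorems surveyed in \cite{DZ} concern exactly solvable models and small perturbations of them. Our main result, Theorem~\ref{thm:main}, gives convergence to the directed landscape and to the KPZ fixed point for {\it every} system satisfying Assumption 1. For example, if $y_k = k$, then for every bounded sequence $b$,
\begin{equation}
\label{eq:flat}
t^{-1/3}\left(Y_0(t) - t\right) \Ra 2^{-2/3}\chi_1,\quad t \to \infty,
\end{equation}
where $\chi_1$ has the GOE Tracy--Widom distribution.

\subsubsection{The method} Increasing $b_k$ adds a reversible motion of the $k$th particle to the dynamics. The difference of two semigroups is therefore a time integral of a Dirichlet form. Quastel and Sarkar \cite{QS} compared exclusion processes by estimating the size of such an integral. Our starting point is that, for suitable initial distributions, the integral has a {\it sign}. The resulting Theorem~\ref{thm:comp} is a nonreversible relative of the censoring inequality of Peres and Winkler \cite{PW}. It places a general system between the systems with coefficients $0$ and $\ol b$.

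An identity of Borodin and Olshanski \cite{BO} and the color-position symmetry of ASEP \cite{AAV, BoBu} show that these two bounds agree to leading order. This gives a lower bound for general initial conditions, and time reversal turns it into an upper bound. The last step uses the characterization of the directed landscape by Dauvergne and Zhang \cite{DZ}.

\subsection{Motivation and historical review}
Rank-based Brownian systems were introduced as models of equity markets \cite{BFK}. One-sided infinite systems go back to \cite{PP}. For their stationary gap distributions see \cite{Sar1, ST, BB}, and for their fluctuations see \cite{DT}. Finite systems with asymmetric collisions were introduced by Karatzas, Pal and Shkolnikov \cite{KPS}, who obtained them as limits of interacting random walks. We use an approximation of this kind. Infinite systems with asymmetric collisions were constructed in \cite{Sar1, BBR1, BBR2}. The comparison techniques of \cite{SarComp} vary the drifts, the initial conditions and the collision parameters while the driving noise is kept fixed. Theorem~\ref{thm:comp} varies the diffusion coefficients.

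\subsection{Organization of the paper}
In Section 2, we state the existence theorem and the basic properties of the systems. Section 3 contains the comparison theorem and the limit theorems. All of these are proved in Section 4. Three auxiliary lemmata are collected in the Appendix.

\section{Existence and Basic Properties}

\subsection{Existence}
For a finite interval $I = [M,N]$, the gaps solve a Skorokhod problem in the orthant with a reflection matrix of Harrison--Reiman type \cite{HR, KPS}. The solution exists and is unique. Together with the processes $\ell_k$, it is a Lipschitz function of the driving paths in the uniform norm. This remains true for driving paths with jumps \cite[Section 14.2]{Whitt}.

Let $\CW$ be the set of nondecreasing sequences $y \in [-\infty, \infty)^{\MZ}$, not identically $-\infty$, such that
$$
\varliminf_{k \to -\infty}y_k/k > 0.
$$
A particle with $y_k = -\infty$ is absent, and we set $Y_k \equiv -\infty$. Let $I(y) := \{k \mid y_k > -\infty\}$. In this way one-sided systems are included.

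\begin{thm}
\label{thm:exist}
Let $y \in \CW$. As $M \to -\infty$ and $N \to \infty$, the finite systems on $[M,N]\cap I(y)$ started from $y$ converge a.s., coordinatewise and locally uniformly in time, to a system on $I(y)$ started from $y$.
\end{thm}

An infinite system always means this limit, called the {\it approximative version} in \cite{Sar1}. The {\it packed system} $W^i_k(s,t)$, $t \ge s$, consists of the particles of ranks $k \ge i$, all started from the origin at time $s$ and driven by the increments of $(B_k)$ after that time. We write $W_k(t) := W^0_k(0,t)$.

\subsection{Basic properties}
A {\it forced system} on $[M,N]$ is a solution of~\eqref{eq:main} in which $\ell_{M-1}$ and $\ell_N$ are given continuous nondecreasing processes starting from zero. A block of consecutive particles of a larger system is an example. If $\ell_{M-1}(t) = \la t$ and $\ell_N(t) = \mu t$, we say that the system has {\it forces} $(\la, \mu)$.

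Define weights by $w_0 = 1$ and $w_{k+1}a_{k+1} = w_kb_k$. They make the collision terms cancel in $\sum w_kY_k$; a cancellation of this type is also used in \cite{BBR2}. Note that
\begin{equation}
\label{eq:weights}
w_k \le w_ka_k \le (1 + \ol b)\rho^{k-j}w_j,\quad k \ge j.
\end{equation}

\begin{lemma}
\label{lemma:contract}
Let $Y$ and $Y'$ be forced systems on $[M,N]$ with the same coefficients and the same Brownian motions. Assume that $\ell'_{M-1} - \ell_{M-1}$ is nondecreasing. Then
$$
\sum_{k=M}^Nw_k\bigl(Y_k(t) - Y'_k(t)\bigr)^+ \le \sum_{k=M}^Nw_k(y_k - y'_k)^+ + w_Nb_N\ell'_N(t).
$$
The last term can be omitted if $\ell_N - \ell'_N$ is nondecreasing. In particular, if $y \le y'$, then
\begin{equation}
\label{eq:top}
Y_j(t) \le Y'_j(t) + (1 + \ol b)\rho^{N-j}\ell'_N(t).
\end{equation}
\end{lemma}

\begin{cor}
\label{cor:basic}
(a) If $y \le y'$ in $\CW$, then $Y(t) \le Y'(t)$ for all $t$.

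(b) If $Y$ has a bottom particle, then $Y(s + \cdot)$ is the system started from $Y(s)$ and driven by $B(s+\cdot) - B(s)$.

(c) For $i \le j \le k$ and $s \le r \le t$, we have
$$
Y_j(t) \ge y_i + W^i_j(0,t),\qquad W^i_k(s,t) \ge W^i_j(s,r) + W^j_k(r,t).
$$
\end{cor}

For $\la, \mu > 0$, let $y^{\la,\mu}$ be the random sequence with $y_0 = 0$ and independent gaps, distributed as $\mathrm{Exp}(\la)$ below rank $0$ and as $\mathrm{Exp}(\mu)$ above it. Let $Y^{\la,\mu}$ be a finite system with forces $(\la,\mu)$ started from $y^{\la,\mu}$.

\begin{lemma}
\label{lemma:reversal}
The following statements hold under Assumption 1, and also for $b \equiv 0$.

(a) For every $t$, the gaps of $Y^{\la,\la}(t)$ are independent $\mathrm{Exp}(\la)$ random variables.

(b) Take integers $j \ge 0$, $D \ge 1$, and the interval $I = [-D, j+D]$. Let $\eta^{\la,\mu} := Y^{\la,\mu}_j(t) - j - t$, and define $\check\eta^{\la,\mu}$ in the same way for the coefficients $\check b_k := b_{j-k}$. Then for all Borel $\psi \ge 0$,
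\begin{equation}
\label{eq:reversal}
\ME\,\psi\bigl(\eta^{\la,\mu}\bigr) = e^{-K}\,\ME\Bigl[e^{(\la-\mu)\check\eta^{\mu,\la}}\psi\bigl(\check\eta^{\mu,\la}\bigr)\Bigr],\qquad K := \int_{\mu}^{\la}(v-1)\Bigl(t - \frac jv\Bigr)\,\md v.
\end{equation}
\end{lemma}

For $\psi \equiv 1$, this is an identity of the type found by Rains \cite{Rains} and by Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}; see \cite{LNS} for interacting diffusions. What matters for us is that $K$ does not depend on $b$.

\section{Comparison and Long-Term Behavior}

\subsection{Comparison of systems with different diffusion coefficients}

\begin{defn}
Take integers $M \le N$ and reals $c_1 < c_2$. The {\it bridge initial condition} is the following random $y \in \CW$. We let $y_k = -\infty$ for $k < M$ and $y_k = c_2$ for $k \ge N$. The remaining coordinates $y_M \le \ldots \le y_{N-1}$ are the order statistics of $N - M$ independent uniform points of $[c_1,c_2]$. For $M = N$, this is a packed initial condition.
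\end{defn}

\begin{thm}
\label{thm:comp}
Let $Y$ and $Y'$ have coefficients $b$ and $b'$, where $b_k \ge b'_k$ for all $k$; the case $b' \equiv 0$ is allowed. Start both from a bridge initial condition $y$. Then for all $t \ge 0$ and all test functions $F, G$ of the coordinates $k \ge M$,
$$
\ME\bigl[F(y)G(Y(t))\bigr] \le \ME\bigl[F(y)G(Y'(t))\bigr].
$$
\end{thm}

Let $\Theta_k$ be the largest eigenvalue of a $(k+1)\times(k+1)$ GUE matrix whose entries have unit variance. By \cite{Bar, GTW}, $W^{\circ}_k(t)$ has the law of $\sqrt t\,\Theta_k$. For general coefficients, this remains true up to a small shift of the rank.

\begin{thm}
\label{thm:GUE}
For all integers $0 \le 2m \le k$, all $t > 0$ and all $r \in \BR$,
\begin{equation}
\label{eq:GUE}
\MP(\Theta_k \le r) \le \MP\bigl(W_k(t) \le r\sqrt t\bigr) \le \MP(\Theta_{k-2m} \le r) + 2(1 + \ol b)\rho^m.
\end{equation}
\end{thm}

\subsection{The scaling limit}
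Let $n \to \infty$ along any sequence of real numbers. We allow the sequence $b$ to depend on $n$, provided that
\begin{equation}
\label{eq:growth}
\ol b = o\bigl(n^{1/3}/\log n\bigr).
\end{equation}
Of course, this holds for any fixed system. Extend the Brownian motions $B_k$ to negative times. Let $k_n(x,t) := \lfloor nt\rfloor + \lfloor 2n^{2/3}x\rfloor$. With $i = k_n(u,s)$ and $j = k_n(x,t)$, define
\begin{align*}
h_n(x,t) &:= n^{-1/3}\bigl(Y_j(nt) - j - nt\bigr),\\
\CL_n(u,s;x,t) &:= n^{-1/3}\bigl(W^i_j(ns,nt) - (j-i) - n(t-s)\bigr).
\end{align*}
We call $h_n(\cdot,0)$ the {\it profile} of the initial condition. Our main result is as follows.

\begin{thm}
\label{thm:main}
Assume~\eqref{eq:growth}.

(a) The finite-dimensional distributions of $\CL_n$ converge to those of the directed landscape $\CL$.

(b) Take initial conditions $y^n \in \CW$ with profiles $f_n$, and an upper semicontinuous function $f : \BR \to [-\infty,\infty)$, $f \not\equiv -\infty$. Assume that:

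\smallskip

\quad (i) there is a $C > 0$ such that $f_n(x) \le C(1 + |x|)$ for all $n$ and $x$;

\quad (ii) $\varlimsup f_n(x_n) \le f(x)$ whenever $x_n \to x$;

\quad (iii) for every $x$, there are $x_n \to x$ with $f_n(x_n) \to f(x)$.

\smallskip

\noindent Then $h_n(x,t)$ converges to $\fh_tf(x)$ in the sense of finite-dimensional distributions in $x \in \BR$ and $t > 0$. This convergence holds jointly with (a), and jointly for finitely many such sequences of initial conditions.
\end{thm}

\begin{exm}
Let $y_k = k$, so that $f \equiv 0$. By \cite{Joh}, $\fh_1f(0)$ has the law of $2^{-2/3}\chi_1$. Since $b$ may depend on $n$, we can shift all ranks by $\lfloor n\rfloor$, and we obtain~\eqref{eq:flat}.
\end{exm}

\begin{exm}
Let $y = y^{1,1}$, a Poisson process with a point added at the origin. Condition on $y$ and use Lemma~\ref{lemma:walk}. We get that $h_n$ converges to the stationary KPZ fixed point $\fh_t\CB$.
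\end{exm}

\begin{exm}
Let $\si_k \equiv 1$ and $q_k^+ \equiv p \in (1/2,1)$ in~\eqref{eq:def}. This is the model of \cite{SS, BBR2}, up to reflection. Here $\gamma = 2p-1$, and Theorem~\ref{thm:main} applies to $Y(t/\gamma)$, with $b_k \equiv (1-p)/(2p-1)$. We may even let $p \to 1/2$, as long as~\eqref{eq:growth} holds. When $\ol b$ is of order $n^{1/3}$, we are in the regime of \cite{BBR2}, where the limit is the KPZ equation. So one cannot expect to improve the exponent $1/3$ in~\eqref{eq:growth}.
\end{exm}

\begin{exm}
Let $(b_k)$ be any bounded random sequence of positive numbers, independent of the Brownian motions. Then Theorem~\ref{thm:main} holds for every realization, with nonrandom centering and scaling.
\end{exm}

\begin{rmk}
We make no claim about systems with rank-dependent drifts, or about systems which violate~\eqref{eq:skew}.
\end{rmk}

\section{Proofs}

\subsection{Proof of Lemma~\ref{lemma:contract}}
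The processes $\Delta_k := Y_k - Y'_k$ are continuous and of finite variation. Hence $\md\Delta_k^+ = \theta_k\,\md\Delta_k$, where $\theta_k := 1(\Delta_k > 0)$. By the choice of the weights,
\begin{align*}
\md\sum_{k=M}^Nw_k\Delta_k^+ = {}& \sum_{k=M}^{N-1}w_kb_k(\theta_{k+1} - \theta_k)\,\md(\ell_k - \ell'_k)\\
&+ w_Ma_M\theta_M\,\md(\ell_{M-1} - \ell'_{M-1}) - w_Nb_N\theta_N\,\md(\ell_N - \ell'_N).
\end{align*}
Let $M \le k < N$. When $\ell_k$ grows, we have $Y_k = Y_{k+1}$, and so $\theta_{k+1} \le \theta_k$. When $\ell'_k$ grows, we have $\theta_{k+1} \ge \theta_k$. Thus the first sum is nonpositive. The second term is nonpositive by assumption. The third is at most $w_Nb_N\,\md\ell'_N$, and is nonpositive if $\ell_N - \ell'_N$ is nondecreasing. Finally,~\eqref{eq:top} follows from~\eqref{eq:weights}. \qed

\subsection{Proof of Lemma~\ref{lemma:reversal}}

\subsubsection{Lattice systems} We introduce two kinds of Markov chains $X = (X_k)_{k \in I}$ on nondecreasing integer sequences. In both, the coordinate $X_k$ attempts to decrease by one at rate $a_k$ and to increase by one at rate $b_k$. Attempts which would violate the order are suppressed. The case $b \equiv 0$ is allowed.

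\smallskip

{\it Finite chains.} Here $I = [M,N]$ with $M < N$, and there are parameters $\al, \be \in (0,1]$. The rate at which $X_M$ decreases is multiplied by $\al$, and the rate at which $X_N$ increases is multiplied by $\be$. We let $\nu(\xi) := \al^{-\xi_M}\be^{\xi_N}$.

\smallskip

{\it One-sided chains.} Here $I = [M,\infty)$, and the state space $E_c$ consists of the sequences $\xi$ with $\xi_k = c$ for all large $k$. We set $\al = 1$, $\be = 0$, $\nu \equiv 1$. The total jump rate is at most $(1 + 2\ol b)(1 + |\xi|)$, where $|\xi| := \sum_k(c - \xi_k)$. By comparison with a linear birth process, the chain does not explode, and $\ME|X(t)|$ is locally bounded in $t$.

\smallskip

Let $\hat X$ be the chain obtained by exchanging $a_k$ and $b_k$ for all $k$. Denote the transition probabilities of $X$ and $\hat X$ by $p_t$ and $\hat p_t$. The updates $\xi_k \mapsto (\xi_k - 1)\vee\xi_{k-1}$ and $\xi_k \mapsto (\xi_k+1)\wedge\xi_{k+1}$ are monotone maps. Therefore, both semigroups preserve nondecreasing functions.

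\begin{lemma}
\label{lemma:lattice-reversal}
For chains of both kinds, $\nu(\xi)p_t(\xi,\xi') = e^{-(\al-\be)t}\nu(\xi')\hat p_t(\xi',\xi)$.
\end{lemma}

\begin{proof}
By inspection, the jump rates satisfy $\nu(\xi)Q(\xi,\xi') = \nu(\xi')\hat Q(\xi',\xi)$ for $\xi \ne \xi'$. The total jump rate of $X$ at $\xi$ is
$$
\al a_M + \be b_N + \sum_k1(\xi_k < \xi_{k+1})(a_{k+1} + b_k),
$$
where the second term is absent for a one-sided chain. Since $a_k - b_k = 1$ for all $k$, exchanging $a$ and $b$ decreases this expression by exactly $\al - \be$. Now compare the probability density of a path of $X$ on $[0,t]$ with that of the reversed path for $\hat X$, and integrate over all paths from $\xi$ to $\xi'$.
\end{proof}

Let $\La_k(t)$ be the amount of time in $[0,t]$ during which $X_k = X_{k+1}$. At the ends of $I$, let $\La_{M-1}(t) := (1-\al)t$ and, for finite chains, $\La_N(t) := (1-\be)t$. Then
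\begin{equation}
\label{eq:lattice}
X_k(t) + t = X_k(0) + S_k(t) + a_k\La_{k-1}(t) - b_k\La_k(t),
\end{equation}
where $S_k$ are orthogonal martingales with $\langle S_k\rangle_t = \si_k^2t - a_k\La_{k-1}(t) - b_k\La_k(t)$. Define
$$
X^{\eps}_k(t) := \eps X_k(\eps^{-2}t) + \eps^{-1}t.
$$

\begin{lemma}
\label{lemma:finite-limit}
Take finite chains with $\al = 1 - \eps\la$ and $\be = 1 - \eps\mu$, where $\la,\mu \ge 0$. If $X^{\eps}(0) \Ra y$ as $\eps \to 0$, then $X^{\eps}$ converges weakly to the system with forces $(\la,\mu)$ started from $y$.
\end{lemma}

\begin{proof}
By~\eqref{eq:lattice}, $X^{\eps}$ solves the same Skorokhod problem as that system, with $\eps S_k(\eps^{-2}t)$ in place of $\si_kB_k(t)$ and $\eps\La_k(\eps^{-2}t)$ in place of $\ell_k(t)$. By Doob's inequality and the Lipschitz property, $\eps\La_k(\eps^{-2}t)$ is bounded in probability. Hence the bracket of $\eps S_k(\eps^{-2}t)$ tends to $\si_k^2t$. These martingales have jumps of size $\eps$, so they converge jointly to $(\si_kB_k)$ by the martingale central limit theorem. The Lipschitz property completes the proof.
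\end{proof}

\subsubsection{Proof of (a)} For $\al = \be < 1$, Lemma~\ref{lemma:lattice-reversal} shows that the measure $\nu(\xi) = \prod_k\al^{\xi_{k+1} - \xi_k}$ is invariant. The chain commutes with translations, so independent geometric gaps with ratio $\al$ are stationary. Apply Lemma~\ref{lemma:finite-limit}.

\subsubsection{Proof of (b)} Take $\al, \be < 1$ and $z \in \MZ$. On $\{\xi_0 = 0\}$, the measure $\nu$ has total mass $(1-\al)^{-D}(1-\be)^{-j-D}$. After normalization, it has independent geometric gaps, with ratio $\al$ below rank $0$ and ratio $\be$ above it. Start $X$ from this law.

On $\{\xi'_j = z\}$, the measure $\nu$ has total mass $(\be/\al)^z(1-\al)^{-j-D}(1-\be)^{-D}$, and the same description holds with rank $j$ in place of rank $0$. Start $\hat X$ from this law. Then $\check X_k := z - \hat X_{j-k}$ is a chain of the same form as $X$, including its initial law, with $(\check b, \be, \al)$ in place of $(b, \al, \be)$.

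Summing the identity of Lemma~\ref{lemma:lattice-reversal} over these two sets, we get
$$
\MP\bigl(X_j(s) = z\bigr) = \Bigl(\frac{1-\be}{1-\al}\Bigr)^je^{-(\al-\be)s}\Bigl(\frac{\be}{\al}\Bigr)^z\,\MP\bigl(\check X_j(s) = z\bigr).
$$
Now let $\al = 1 - \eps\la$, $\be = 1 - \eps\mu$, $s = \eps^{-2}t$ and $z = \eps^{-1}r - \eps^{-2}t$. We have
$$
\log(\be/\al) = \eps(\la-\mu) + \eps^2(\la^2-\mu^2)/2 + O(\eps^3).
$$
Thus the factor in front of the last probability converges, locally uniformly in $r$, to
$$
(\mu/\la)^j\exp\bigl((\la-\mu)r - t(\la^2-\mu^2)/2\bigr) = e^{-K}e^{(\la-\mu)(r-j-t)}.
$$
Lemma~\ref{lemma:finite-limit} gives~\eqref{eq:reversal} for continuous $\psi$ with compact support, and hence for all Borel $\psi \ge 0$. \qed

\subsection{Proof of Theorem~\ref{thm:exist}}
We use the following comparison result for the Skorokhod problem \cite[Theorem 3.1]{SarComp}. If the initial gaps are decreased, and nonincreasing functions are added to the paths driving the gaps, then the increments of every $\ell_k$ can only increase. In particular, these increments increase with the interval $[M,N]$.

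It therefore suffices to show that, for fixed $j$ and $T$, the variable $\ell_{j-1}(T)$ is bounded in probability uniformly in $M$ and $N$. Indeed, each $\ell_k$ then converges a.s., uniformly on $[0,T]$. So does each $Y_k$, and the relations $\int(Y_{k+1} - Y_k)\,\md\ell_k = 0$ pass to the limit.

By the same comparison result, we may assume that $y$ is real-valued and constant for $k \ge 0$. We may also add forces $(\la,\la)$, where we choose $\la$ so that $1/\la < \varliminf_{k \to -\infty}y_k/k$. Let $Y' := Y^{\la,\la}$ on the same interval, started from $y' := y^{\la,\la}$.

By Lemma~\ref{lemma:reversal} (a), the gaps of $Y'$ have constant means. This is a linear system for the numbers $\ME\ell'_k(T)$, whose matrix is the invertible reflection matrix. Since $a_k - b_k = 1$, its solution is $\ME\ell'_k(T) = \la T$. Next, sum the equations~\eqref{eq:main} over $k \ge j$ with weights $w_k$, and apply Lemma~\ref{lemma:contract}:
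\begin{align*}
w_ja_j\bigl(\ell_{j-1}(T) - \ell'_{j-1}(T)\bigr) &= \sum_{k=j}^Nw_k\bigl(Y_k(T) - Y'_k(T)\bigr) - \sum_{k=j}^Nw_k(y_k - y'_k)\\
&\le \sum_{k \in \MZ}w_k(y_k - y'_k)^+ + \sum_{k \ge j}w_k|y_k - y'_k|.
\end{align*}
By the law of large numbers, $y_k \le y'_k$ for all sufficiently negative $k$, and $y'_k = O(k)$ as $k \to \infty$. By~\eqref{eq:weights}, the right-hand side is a.s. finite. It does not depend on $M$ and $N$. \qed

\subsection{Proof of Corollary~\ref{cor:basic}}
For (a), apply Lemma~\ref{lemma:contract} to the approximating systems, restricted to ranks in $I(y)$.

For (b), let $M$ be the bottom rank. Let $Y^N$ be the approximating system on $[M,N]$, and let $\tilde Y^N$ be the system on $[M,N]$ started at time $s$ from $Y(s)$. The restriction of $Y$ to $[M,N]$ is a forced system. By Lemma~\ref{lemma:contract}, we have $Y(s) \le Y^N(s)$, and then $Y \le \tilde Y^N \le Y^N$ after time $s$. Let $N \to \infty$.

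Part (c) follows from (a) and (b), because the dynamics commutes with translations. \qed

\subsection{Proof of Theorem~\ref{thm:comp}}
We first prove the lattice version.

\begin{lemma}
\label{lemma:censor}
Let $P_t$ and $P'_t$ be the semigroups of the one-sided chains on $E_c$ with coefficients $b \ge b'$. Let $\phi \ge 0$ be a nondecreasing function on $E_c$ with finite support. Then $\phi_s(\xi) := \sum_{\xi'}\phi(\xi')p_s(\xi',\xi)$ is nondecreasing in $\xi$. Moreover, for every bounded nondecreasing $G$,
$$
\sum_{\xi}\phi(\xi)P_tG(\xi) \le \sum_{\xi}\phi(\xi)P'_tG(\xi).
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:lattice-reversal}, $\phi_s = e^{-s}\hat P_s\phi$, where $\hat P_s$ is the semigroup of $\hat X$. Hence $\phi_s$ is nondecreasing. So is $G_s := P'_{t-s}G$.

Let $\CA$ and $\CA'$ be the two generators. Then $\partial_sG_s = -\CA'G_s$, and both $\CA G_s$ and $\CA'G_s$ are bounded by a constant times $1 + |\xi|$. Dynkin's formula gives
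$$
\sum_{\xi}\phi(\xi)\bigl(P_tG - P'_tG\bigr)(\xi) = \int_0^t\sum_{\xi}\phi_s(\xi)\,(\CA - \CA')G_s(\xi)\,\md s,
$$
with absolute convergence. Since $a_k - a'_k = b_k - b'_k$, the operator $\CA - \CA'$ moves the $k$th coordinate up and down at the {\it same} rate $b_k - b'_k$. Let $e_k$ be the $k$th unit vector, and pair each move with its reverse. The integrand becomes
$$
-\sum_k(b_k - b'_k)\sum_{\xi:\ \xi,\, \xi + e_k \in E_c}\bigl(\phi_s(\xi + e_k) - \phi_s(\xi)\bigr)\bigl(G_s(\xi+e_k) - G_s(\xi)\bigr),
$$
which is nonpositive.
\end{proof}

The constant sequence $c$ is the largest element of $E_c$, so its indicator is an admissible $\phi$. We denote by $V$ the one-sided chain with $M = 0$ started from the zero sequence.

\begin{lemma}
\label{lemma:infinite-limit}
Fix $N_0 \ge M$. Take one-sided chains with deterministic initial conditions, constant for $k \ge N_0$, such that $X^{\eps}(0) \to y$. Then $X^{\eps}(t) \Ra Y(t)$ in the product topology, for every $t$.
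\end{lemma}

\begin{proof}
For $N \ge N_0$, let $X^N$ be the finite chain on $[M,N]$ with $\al = \be = 1$, with the same initial values and the same attempted jumps. Then $X_k \le X^N_k$. By Lemma~\ref{lemma:finite-limit} and Theorem~\ref{thm:exist}, it suffices to prove
\begin{equation}
\label{eq:trunc}
\ME\bigl(X^N_k(s) - X_k(s)\bigr) \le C\rho^{N-k}(N - M + 2)\sqrt s,\quad s \ge 0,
\end{equation}
where $C$ depends only on $\ol b$. For $b \equiv 0$, the left-hand side vanishes. Otherwise,~\eqref{eq:lattice} gives
\begin{equation}
\label{eq:weighted-mean}
\sum_{k=M}^Nw_k\,\ME\bigl(X^N_k(s) - X_k(s)\bigr) = w_Nb_N\,\ME\La_N(s),
\end{equation}
where $\La$ corresponds to $X$. Let $c := X_{N_0}(0)$. For $j > N$, it also follows from~\eqref{eq:lattice} that
\begin{equation}
\label{eq:recursion}
\ME\La_{j-1}(s) \le \rho\,\ME\La_j(s) + \bigl(\ME X_j(s) + s - c\bigr)^+.
\end{equation}
Let $X^{\circ}$ be the chain with $b \equiv 0$ started from the constant sequence $c$. By monotonicity and Lemma~\ref{lemma:censor}, $\ME X_j(s) \le \ME X^{\circ}_j(s)$. The process $U_k(s) := X_k^{\circ}(s) + s - c$ is the martingale $S^{\circ}_k$ reflected off $U_{k-1}$. Hence $\sup|U_k| \le \sup|U_{k-1}| + 2\sup|S^{\circ}_k|$, with suprema over $[0,s]$. By Doob's inequality, the last term in~\eqref{eq:recursion} is at most $4(j - M + 1)\sqrt s$.

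Iterating~\eqref{eq:recursion} and using $\La_j(s) \le s$, we get $\ME\La_N(s) \le C(N-M+2)\sqrt s$. Now~\eqref{eq:weights} and~\eqref{eq:weighted-mean} give~\eqref{eq:trunc}.
\end{proof}

To prove Theorem~\ref{thm:comp}, let $c := \lfloor c_2/\eps\rfloor$ and
$$
A := \{\xi \in E_c \mid \xi_M \ge c_1/\eps,\ \xi_N = c\}.
$$
This set is finite, and its indicator is nondecreasing on $E_c$. If $\xi$ is uniform on $A$, then $\eps\xi$ converges weakly to the bridge initial condition. Apply Lemma~\ref{lemma:censor} at time $\eps^{-2}t$, with $\phi(\xi) = 1_A(\xi)F(\eps\xi)/|A|$, to the function $G(\eps\xi + \eps^{-1}t)$. Then let $\eps \to 0$, using Lemma~\ref{lemma:infinite-limit} conditionally on the initial values. \qed

\subsection{Proof of Theorem~\ref{thm:GUE}}
The first inequality follows from Theorem~\ref{thm:comp} with $b' \equiv 0$. By the same theorem, it suffices to prove the second one for $b \equiv \ol b$.

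In that case, the points $-V_k - k - 1$, $k \ge 0$, form an ASEP started from the negative integers, with right jump rate $1 + \ol b$ and left jump rate $\ol b$. The ratio of these rates is $\rho$, and their difference is $1$. Fix a time $s > 0$ and an integer $v \ge 0$. Let $J$ be the number of particles in $[v,\infty)$ at time $s$, so that
\begin{equation}
\label{eq:current}
\{J \ge k+1\} = \{V_k(s) \le -v-k-1\}.
\end{equation}

\begin{prop}[Borodin and Olshanski \cite{BO}]
There is a random infinite set $\mathcal X \subseteq \{0,1,\ldots\}$, the discrete Laguerre ensemble, whose law depends on $s$ and $v$ but not on $\rho$, such that for all $\theta > 0$,
\begin{equation}
\label{eq:BO}
\ME\prod_{i \ge 0}\frac1{1 + \theta\rho^{J+i}} = \ME\prod_{z \in \mathcal X}\frac1{1 + \theta\rho^z}.
\end{equation}
\end{prop}

(In the introduction of the preprint version of \cite{BO}, the first product starts at $i = 1$. The case $s = 0$ shows that it should start at $i = 0$. A shift of $\mathcal X$ by one would not affect~\eqref{eq:J} below.)

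Take $\theta = \rho^{1/2-l}$ with an integer $l$, and let $\rho \to 0$. The two products tend uniformly to $1(J \ge l)$ and $1(\min\mathcal X \ge l)$. Also, $J \Ra J^{\circ}$, because the probability of a left jump before time $s$ tends to zero. Thus $\min\mathcal X$ has the law of $J^{\circ}$.

Now return to the given $\rho$, and take $\theta = \rho^{m-k-1}$. If $J \ge k+1$, the first product in~\eqref{eq:BO} is at least $1 - \rho^m/(1-\rho)$. If $\min\mathcal X \le k - 2m$, the second product is at most $\rho^m$. Since $1/(1-\rho) = 1 + \ol b$, we get
\begin{equation}
\label{eq:J}
\MP(J \ge k+1) \le \MP(J^{\circ} \ge k + 1 - 2m) + 2(1 + \ol b)\rho^m.
\end{equation}
By~\eqref{eq:current}, this means that for all integers $z \le -k-1$,
$$
\MP\bigl(V_k(s) \le z\bigr) \le \MP\bigl(V^{\circ}_{k-2m}(s) \le z + 2m\bigr) + 2(1 + \ol b)\rho^m.
$$
Let $s = \eps^{-2}t$ and $z = \lfloor\eps^{-1}r'\sqrt t - \eps^{-2}t\rfloor$ with $r' > r$. Let $\eps \to 0$, using Lemma~\ref{lemma:infinite-limit}, and then let $r' \downarrow r$. \qed

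\subsection{Proof of Theorem~\ref{thm:main}}

\subsubsection{Overview of the proof}
We use two known results about the directed landscape.

\begin{prop}[{Dauvergne, Ortmann and Vir\'ag \cite[Theorem 1.5]{DOV}}]
\label{prop:DOV}
We have $\CL_n^{\circ} \Ra \CL$, uniformly on compact subsets of $\{(u,s;x,t) \mid s < t\}$.
\end{prop}

After Brownian scaling, our parametrization differs from that of \cite{DOV} by an $o(1)$ change of the arguments and by a reflection of space, which preserves the law of $\CL$.

\begin{prop}[{Dauvergne and Zhang \cite[Theorem 1.1]{DZ}}]
\label{prop:DZ}
Let $\CM(u,s;x,t)$ be real random variables indexed by rational $u, x$ and $s < t$. Assume that:

(a) $\CM(u,s;v,r) + \CM(v,r;x,t) \le \CM(u,s;x,t)$ for $s < r < t$;

(b) for $s_1 < \ldots < s_d$, the arrays $\CM(\cdot,s_i;\cdot,s_{i+1})$ are independent;

(c) for each $(u,s)$, the array $\CM(u,s;\cdot,\cdot)$ has the same law as $\CL(u,s;\cdot,\cdot)$.

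\noindent Then $\CM$ extends continuously to a directed landscape.
\end{prop}

Fix $t > 0$, points $x_1, \ldots, x_d$, and a test function $G$ on $\BR^d$. For an initial condition $y$ and a function $f$, let
$$
\Phi_n(y) := \ME G\bigl(h_n(x_1,t), \ldots, h_n(x_d,t)\bigr),\qquad \Phi(f) := \ME G\bigl(\fh_tf(x_1), \ldots, \fh_tf(x_d)\bigr).
$$
Both functionals are nondecreasing. The next three lemmata hold for all coefficients satisfying~\eqref{eq:growth}. In particular, they remain true after shifts and reflections of the sequence $b$ which depend on $n$.

\begin{lemma}
\label{lemma:packed}
We have $\CL_n(0,0;\cdot,t) \Ra \CL(0,0;\cdot,t)$ locally uniformly. The sequence $\sup_x\CL_n(0,0;x,t)$ is bounded in probability.
\end{lemma}

\begin{lemma}
\label{lemma:lower}
Assume that the profiles of $y^n \in \CW$ converge locally uniformly to a continuous function $f$ with $f(x) \le C(1+|x|)$. Then $\varliminf\Phi_n(y^n) \ge \Phi(f)$.
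\end{lemma}

\begin{lemma}
\label{lemma:upper}
Under the assumptions of Theorem~\ref{thm:main} (b), for $d = 1$ we have $\varlimsup\Phi_n(y^n) \le \Phi(f)$.
\end{lemma}

We first deduce the theorem from these lemmata, and prove them afterwards.

\smallskip

{\it Step 1. Continuous profiles.} Assume that $f_n \to f$ locally uniformly, $f$ is continuous, and (i) holds. By Lemmata~\ref{lemma:lower} and~\ref{lemma:upper}, $h_n(x,t) \Ra \fh_tf(x)$ for each $x$. By Lemma~\ref{lemma:lower}, every weak limit point of $(h_n(x_l,t))_l$ dominates $(\fh_tf(x_l))_l$. The marginals agree, so Lemma~\ref{lemma:ordered} gives
\begin{equation}
\label{eq:fixed-time}
\bigl(h_n(x_l,t)\bigr)_{l \le d} \Ra \bigl(\fh_tf(x_l)\bigr)_{l \le d}.
\end{equation}

{\it Step 2. The packed system at several times.} Let $0 < t_1 < t_2 < \ldots$, and write
$$
g_n^r := \CL_n(0,0;\cdot,t_r),\qquad g^r := \CL(0,0;\cdot,t_r).
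$$
We claim that $(g^1_n, \ldots, g^r_n) \Ra (g^1, \ldots, g^r)$ locally uniformly. For $r = 1$, this is Lemma~\ref{lemma:packed}.

Assume the claim for $r$. By Lemma~\ref{lemma:packed} and the Skorokhod representation, along a subsequence we may assume that this convergence is almost sure, and that $\sup_xg^r_n(x)$ converges a.s. to a finite limit. Restart the system at time $nt_r$, using Corollary~\ref{cor:basic} (b), and apply~\eqref{eq:fixed-time} conditionally. The conditional finite-dimensional distributions of $g_n^{r+1}$ converge to those of $\fh_{t_{r+1} - t_r}g^r$. (Rounding may shift ranks by one, which is harmless by Lemma~\ref{lemma:packed}.) This is the conditional law of $g^{r+1}$ given $g^1, \ldots, g^r$. Tightness of $g^{r+1}_n$ follows from Lemma~\ref{lemma:packed}. The claim is proved.

\smallskip

{\it Step 3. Rational points.} By Lemma~\ref{lemma:packed}, each sequence $\CL_n(u,s;x,t)$ is tight. Let $\CM$ be a joint weak limit point over all rational arguments. It satisfies condition (a) of Proposition~\ref{prop:DZ} by Corollary~\ref{cor:basic} (c), condition (b) by independence of Brownian increments, and condition (c) by Step 2. Thus $\CM$ is the restriction of a directed landscape $\CL$.

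\smallskip

{\it Step 4. Arbitrary points.} Take real $s < t$, a real $x$, and $u_n \to u$. Let $\CM_*$ be a limit point of $\CL_n(u_n,s;x,t)$, jointly with $\CM$. By Lemma~\ref{lemma:packed}, it has the law of $\CL(u,s;x,t)$. Take rational $s < s' < t' < t$ and rational $u', x'$ with $|u'-u| \le s'-s$ and $|x'-x| \le t - t'$. By Corollary~\ref{cor:basic} (c),
$$
\CL_n(u_n,s;x,t) - \CL_n(u',s';x',t') \ge \CL_n(u_n,s;u',s') + \CL_n(x',t';x,t).
$$
By Lemma~\ref{lemma:packed}, both terms on the right tend to zero in probability when first $n \to \infty$, and then $s' \downarrow s$ and $t' \uparrow t$. Since $\CL$ is continuous, $\CM_* \ge \CL(u,s;x,t)$ a.s. The laws agree, so equality holds a.s. This proves (a).

\smallskip

{\it Step 5. General profiles.} Choose a countable set $\mathcal D$ such that the points $(u,f(u))$, $u \in \mathcal D$, are dense in the graph of $f$ over $\{f > -\infty\}$. For $u \in \mathcal D$, take $u_n \to u$ as in (iii). By Corollary~\ref{cor:basic} (c),
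$$
h_n(x,t) \ge f_n(u_n) + \CL_n(u_n,0;x,t).
$$
Together with Lemma~\ref{lemma:upper}, this shows that $h_n(x,t)$ is tight. Let $h_*$ be a limit point, jointly with $\CM$. By Step 4, a.s.
$$
h_* \ge \sup_{u \in \mathcal D}\bigl(f(u) + \CL(u,0;x,t)\bigr) = \fh_tf(x).
$$
By Lemma~\ref{lemma:upper}, $h_* \preceq \fh_tf(x)$. Hence $h_* = \fh_tf(x)$ a.s. Every limit has been identified as a function of the same $\CL$, so all the convergences are joint. This proves (b).

\subsubsection{Proof of Lemma~\ref{lemma:packed}}
Let $g_n := \CL_n(0,0;\cdot,t)$. By Theorem~\ref{thm:comp}, there is a coupling with $g_n \le g_n^{\circ}$ everywhere. By Lemma~\ref{lemma:LPP} (a), $\sup g_n$ is bounded above in probability.

Apply Theorem~\ref{thm:GUE} with $m := \lceil(1 + \ol b)\log n\rceil$. Then $\rho^m \le 1/n$, and $m = o(n^{1/3})$ by~\eqref{eq:growth}. So the error term in~\eqref{eq:GUE} vanishes. By Proposition~\ref{prop:DOV}, the shift of the rank by $2m$ does not affect the limit. Thus $g_n(x)$ and $g_n^{\circ}(x)$ have the same weak limit. By Lemma~\ref{lemma:ordered},
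\begin{equation}
\label{eq:pointwise}
g_n^{\circ}(x) - g_n(x) \to 0\ \mbox{in probability, for each } x.
\end{equation}

It remains to exclude narrow downward spikes of $g_n$. Write $W_k$ for $W_k(nt)$. Take integers $i \ge 0$, $l \ge 2$, and reals $r, r' > 0$. Let $U_1 \le \ldots \le U_{l-1}$ be uniform order statistics on $[0,1]$. We claim that
\begin{multline}
\label{eq:spike}
\MP\Bigl(W_{i+l} - W_i < r',\ \min_{0 < k < l}\Bigl[W_{i+k} - W_i - \frac kl(W_{i+l} - W_i)\Bigr] < -r\Bigr)\\
\le \MP\Bigl(\min_{0<k<l}\Bigl[U_k - \frac kl\Bigr] \le -\frac r{r'}\Bigr).
\end{multline}
By Lemma~\ref{lemma:censor}, $\MP(V(s) = \xi)$ is nondecreasing in $\xi$. Condition on all coordinates of $V(s)$ other than $V_{i+1}, \ldots, V_{i+l-1}$. These remaining coordinates then have a nondecreasing density with respect to the uniform law on nondecreasing integer sequences in $[V_i, V_{i+l}]$. Such sequences form a finite distributive lattice. By the FKG inequality \cite{FKG}, the conditional law dominates the uniform one.

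The lattice version of the event on the left of~\eqref{eq:spike} is decreasing in these coordinates. It can occur only if $r < \eps(V_{i+l} - V_i) < r'$. In that case the length of $[V_i, V_{i+l}]$ tends to infinity as $\eps \to 0$, and the rescaled uniform sequence converges weakly to $(U_k)$. The event on the left of~\eqref{eq:spike} is open and the one on the right is closed. So~\eqref{eq:spike} follows from Lemma~\ref{lemma:infinite-limit}.

Fix $R, \theta > 0$, and split $[-R,R]$ into cells of length $\de$. Let $i$ and $i + l$ be the ranks corresponding to the ends of a cell, so that $l \sim 2\de n^{2/3}$. Take $r = \theta n^{1/3}$ and $r' = 2l$. By~\eqref{eq:pointwise}, $\MP(W_{i+l} - W_i \ge r') \to 0$. The process $\sqrt l\,(U_k - k/l)$ converges to a standard Brownian bridge, so the right-hand side of~\eqref{eq:spike} tends to $\exp(-\theta^2/(4\de))$.

Therefore, outside an event of probability at most $2R\de^{-1}\exp(-\theta^2/(4\de)) + o(1)$, the function $g_n$ is bounded below on each cell by the smaller of its two endpoint values, minus $\theta$. Combine this with $g_n \le g_n^{\circ}$, with~\eqref{eq:pointwise}, and with the convergence of $g_n^{\circ}$ to a continuous process. Letting $\de \to 0$ and then $\theta \to 0$, we get $\sup_{[-R,R]}(g_n^{\circ} - g_n) \to 0$ in probability. \qed

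\subsubsection{Proof of Lemma~\ref{lemma:lower}}
For constant coefficients, one half of the variational formula~\eqref{eq:LPP} survives in law.

\begin{lemma}
\label{lemma:variational}
Let $b \equiv \ol b$. Let $y$ be deterministic, with bottom rank $M$, and constant for large $k$. Then for $j \ge M$,
$$
\max_{M \le i \le j}\bigl(y_i + W_{j-i}(t)\bigr) \preceq Y_j(t).
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:infinite-limit}, it suffices to prove the lattice version. Let $X$ be a one-sided chain started from $\xi$. The points $X_k + k$ form an ASEP with left rate $1 + \ol b$ and right rate $\ol b$. Use the basic coupling, in which clocks are attached to the edges of $\MZ$. Let $\CN(u,v)$ be the number of particles in $(-\infty,v]$ at time $s$, for the ASEP started from $[u,\infty)$. The basic coupling preserves the order of height functions. Hence the inequality
\begin{equation}
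\label{eq:height}
M + \#\{k \mid X_k(s) + k \le v\} \le i + \CN(\xi_i + i, v),\quad v \in \MZ,\ i \ge M,
\end{equation}
which is true for $s = 0$, is true for all $s$.

We have $\CN(u,v) = \#\{u' \ge u \mid \pi(u') \le v\}$, where $\pi(u')$ is the position of color $u'$ in the multi-species ASEP started from the identity. The color-position symmetry \cite{AAV, BoBu} states that the permutations $\pi$ and $\pi^{-1}$ have the same law. The dynamics is also invariant under changing the signs of colors and positions simultaneously. Therefore, the arrays $(\CN(u,v))_{u,v}$ and $(\CN(-v,-u))_{u,v}$ have the same law. Taking $v = z + j$ in~\eqref{eq:height}, we get
\begin{align*}
\MP(X_j(s) \le z) &\le \MP\bigl(\CN(\xi_i + i, z + j) \ge j - i + 1\ \mbox{for}\ M \le i \le j\bigr)\\
&= \MP\bigl(\CN(-z-j, -\xi_i - i) \ge j-i+1\ \mbox{for}\ M \le i \le j\bigr).
\end{align*}
The particles of the ASEP started from $[-z-j,\infty)$ are distributed as $-z-j+k+V_k(s)$, $k \ge 0$. So the last probability equals $\MP(\xi_i + V_{j-i}(s) \le z\ \mbox{for}\ M \le i \le j)$.
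\end{proof}

Fix $R, \theta > 0$ and let $g := f - 2\theta$. Let $\tilde y^n$ be the bridge initial condition with
$$
M = k_n(-R,0),\quad N = k_n(R,0),\quad c_1 = M + n^{1/3}g(-R),\quad c_2 = N + n^{1/3}g(R).
$$
Its profile $H_n$ converges weakly, uniformly on $[-R,R]$, to a Brownian bridge $H$ from $g(-R)$ to $g(R)$ with diffusion coefficient $2$. We may assume that this convergence is almost sure. Functions on $[-R,R]$ are extended by $-\infty$. Let $\ol\Phi_n$ be the functional $\Phi_n$ for the constant coefficients $\ol b$. By Theorem~\ref{thm:comp}, for every test function $F$ of the values on $[-R,R]$,
\begin{equation}
\label{eq:sandwich}
\ME\bigl[F(H_n)\ol\Phi_n(\tilde y^n)\bigr] \le \ME\bigl[F(H_n)\Phi_n(\tilde y^n)\bigr] \le \ME\bigl[F(H_n)\Phi^{\circ}_n(\tilde y^n)\bigr].
\end{equation}
For this initial condition, the maximum in~\eqref{eq:LPP} is attained at some $i \in [M,N]$. Thus $\Phi_n^{\circ}(\tilde y^n) \to \Phi(H)$ a.s., by Proposition~\ref{prop:DOV}. For $d = 1$, Lemmata~\ref{lemma:variational} and~\ref{lemma:packed} give, a.s.,
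$$
\varliminf_{n \to \infty}\ol\Phi_n(\tilde y^n) \ge \ME\Bigl[G\Bigl(\max_{|u| \le R}\bigl(H(u) + \CL(0,0;x_1-u,t)\bigr)\Bigr)\,\Big|\,H\Bigr] = \Phi(H).
$$
Hence, for $d = 1$,
\begin{equation}
\label{eq:bridge-limit}
\ME\bigl[F(H_n)\Phi_n(\tilde y^n)\bigr] \to \ME\bigl[F(H)\Phi(H)\bigr].
\end{equation}

Now let $d$ be arbitrary. We may assume $\ME F(H) > 0$. Weight the initial condition by $F(H_n)/\ME F(H_n)$. Under this weighting, $(h_n(x_l,t))_l \preceq (h^{\circ}_n(x_l,t))_l$ by~\eqref{eq:sandwich}. The second vector converges weakly, and we have just shown that corresponding coordinates have the same limits. By Lemma~\ref{lemma:ordered},~\eqref{eq:bridge-limit} holds for all $d$.

In~\eqref{eq:bridge-limit}, we can replace $F(H_n)$ by $F(H)$. Test functions are closed under products and generate the Borel $\si$-algebra, so their linear span is dense in $L^1$ of the law of $H$. The functionals $\Phi_n$ are uniformly bounded. Therefore,
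$$
\ME\bigl[1_A\Phi_n(\tilde y^n)\bigr] \to \ME\bigl[1_A\Phi(H)\bigr],\quad\mbox{where}\quad A := \Bigl\{\sup_{[-R,R]}|H - g| < \theta\Bigr\}.
$$
The event $A$ has positive probability. On $A$, for large $n$ we have $\tilde y^n_k \le y^n_k$ for $M \le k \le N$, and hence for all $k$. Thus $\Phi_n(\tilde y^n) \le \Phi_n(y^n)$. On $A$, we also have $H \ge f - 3\theta$ on $[-R,R]$. It follows that
$$
\varliminf_{n \to \infty}\Phi_n(y^n) \ge \Phi\bigl((f - 3\theta)|_{[-R,R]}\bigr).
$$
Let $\theta \to 0$ and $R \to \infty$. \qed

\subsubsection{Proof of Lemma~\ref{lemma:upper}}
\label{sec:upper}
Write $x = x_1$ and $j = k_n(x,t)$. By Theorem~\ref{thm:exist}, we can choose $D = D_n \ge n^2$ so that truncating the system started from $y^n$ to the ranks $[-D, j+D]$ changes $Y_j(nt)$ by at most $1$, with probability at least $1 - 1/n$. The function $G$ is uniformly continuous, so this truncation changes $\Phi_n(y^n)$ by $o(1)$.

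Fix $\ka > C$, and let $\la := 1 + \ka n^{-1/3}$ and $\mu := 1 - \ka n^{-1/3}$. Let $H^+_n$ and $H_n^-$ be the profiles of $y^{\la,\mu}$ and $y^{\mu,\la}$. By Lemma~\ref{lemma:walk}, after passing to a subsequence we may assume that a.s.
$$
\|H^{\pm}_n - H^{\pm}\| \to 0,\quad\mbox{where } H^{\pm} \mbox{ has the law of } \CB(u) \pm 2\ka|u|.
$$
In the notation of Lemma~\ref{lemma:reversal} (b), taken at time $nt$, let
$$
\zeta^+_n := n^{-1/3}\eta^{\la,\mu},\qquad \zeta_n^- := n^{-1/3}\check\eta^{\mu,\la},\qquad \zeta^{\pm} := \fh_tH^{\pm}(x).
$$

{\it Step 1. Lower bounds.} Compare each of the two forced systems with the one-sided system on $[-D,\infty)$ which has the same coefficients and initial values. The error term in~\eqref{eq:top} is at most $2nt(1 + \ol b)\rho^D$, which tends to zero by~\eqref{eq:growth}. Thus Lemma~\ref{lemma:lower} gives, for every test function $\tilde G$ on $\BR$,
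\begin{equation}
\label{eq:cond-lower}
\varliminf_{n \to \infty}\ME\bigl[\tilde G(\zeta_n^{\pm}) \mid H_n^{\pm}\bigr] \ge \ME\bigl[\tilde G(\zeta^{\pm}) \mid H^{\pm}\bigr]\quad\mbox{a.s.}
\end{equation}

{\it Step 2. Time reversal.} By Lemma~\ref{lemma:reversal} (b),
\begin{equation}
\label{eq:tilt}
\ME\,\psi(\zeta_n^+) = e^{-K_n}\,\ME\bigl[e^{2\ka\zeta_n^-}\psi(\zeta_n^-)\bigr].
\end{equation}
The constant $K_n$ does not depend on $b$. A change of variables in~\eqref{eq:reversal} shows that
$$
K_n \to K_{\infty} := \int_{-\ka}^{\ka}v(tv - 2x)\,\md v = \frac23\ka^3t.
$$
For $b \equiv 0$, we have $\zeta^{\pm}_n \Ra \zeta^{\pm}$ by Lemma~\ref{lemma:LPP} (b). Passing to the limit in~\eqref{eq:tilt} in this case, with $\psi$ continuous and compactly supported, we get
\begin{equation}
\label{eq:tilt-limit}
\ME\,\psi(\zeta^+) = e^{-K_{\infty}}\,\ME\bigl[e^{2\ka\zeta^-}\psi(\zeta^-)\bigr],\quad\mbox{and so}\quad \ME e^{2\ka\zeta^-} = e^{K_{\infty}}.
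\end{equation}

Now take general $b$. By~\eqref{eq:tilt}, $\ME e^{2\ka\zeta_n^-} = e^{K_n}$. Together with~\eqref{eq:cond-lower}, this shows that $\zeta_n^-$ is tight. Let $\zeta$ be a weak limit point. Then $\zeta^- \preceq \zeta$ by~\eqref{eq:cond-lower}, while $\ME e^{2\ka\zeta} \le e^{K_{\infty}} = \ME e^{2\ka\zeta^-}$ by Fatou's lemma. Hence $\zeta$ has the law of $\zeta^-$. Comparing~\eqref{eq:tilt} with~\eqref{eq:tilt-limit}, we conclude that $\zeta_n^+ \Ra \zeta^+$.

Fix $c \in \BR$, and let $\Psi_n := \ME[G(\zeta_n^+ + c) \mid H_n^+]$. These random variables are uniformly bounded. By~\eqref{eq:cond-lower}, $\varliminf\Psi_n \ge \Phi(H^+ + c)$ a.s. We have just shown that $\ME\Psi_n \to \ME\Phi(H^+ + c)$. Therefore,
\begin{equation}
\label{eq:L1}
\Psi_n \to \Phi(H^+ + c)\quad\mbox{in } L^1.
\end{equation}

{\it Step 3. Conditioning.} Take a continuous function $g > f$ with $g(u) = 2\ka(1 + |u|)$ for large $|u|$. By (i), (ii) and compactness, for every small $\de > 0$ we have
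$$
f_n(u) \le g(u) - 2\de(1 + |u|)\quad\mbox{for all } u \in \BR \mbox{ and all large } n.
$$
Let $c := g(0)$. By Lemma~\ref{lemma:walk}, the event $A := \{\|H^+ + c - g\| < \de\}$ has positive probability. On $A$, we have $f_n \le H_n^+ + c$ for large $n$. By~\eqref{eq:top} and the choice of $D$, this implies $\Phi_n(y^n) \le \Psi_n + o(1)$, with a deterministic error term. Averaging over $A$ and using~\eqref{eq:L1}, we obtain
\begin{equation}
\label{eq:upper-g}
\varlimsup_{n \to \infty}\Phi_n(y^n) \le \Phi\bigl(g + \de(1 + |\cdot|)\bigr).
\end{equation}

Since $f$ is upper semicontinuous, there are continuous functions $\tilde g_m > f$ decreasing to $f$. The functions
$$
g_m(u) := \min\bigl(2\ka(1+|u|),\ \max(\tilde g_m(u),\, u^2 - m)\bigr)
$$
are admissible choices of $g$, and they also decrease to $f$. The function $\CL(\cdot,0;x,t)$ is continuous and decays parabolically. So all the suprema involved can be restricted to one random compact interval. On a compact interval, maxima commute with decreasing limits of upper semicontinuous functions. Take $g = g_m$ in~\eqref{eq:upper-g}, let $\de \to 0$, and then let $m \to \infty$. This proves Lemma~\ref{lemma:upper}, and with it Theorem~\ref{thm:main}. \qed

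\section{Appendix}

\begin{lemma}
\label{lemma:ordered}
If real random variables $\xi_n \le \xi'_n$ have the same weak limit, then $\xi'_n - \xi_n \to 0$ in probability. Consequently, suppose that $\xi_n \preceq \xi'_n$ in $\BR^d$, that $\xi'_n \Ra \xi$, and that each coordinate of $\xi_n$ converges weakly to the same coordinate of $\xi$. Then $\xi_n \Ra \xi$.
\end{lemma}

\begin{proof}
The nonnegative variables $\arctan\xi'_n - \arctan\xi_n$ have means tending to zero, and both sequences are tight. This proves the first statement. For the second, apply the first to each coordinate of a monotone coupling.
\end{proof}

\begin{lemma}
\label{lemma:walk}
Fix $\ka_{\pm} \in \BR$. Let $H_n$ be the profile of $y^{\la,\mu}$, where $\la = 1 + \ka_-n^{-1/3}$ and $\mu = 1 + \ka_+n^{-1/3}$. Let $H(u) := \CB(u) - 2\ka_{\pm}u$ for $\pm u \ge 0$. Then there is a coupling in which $\|H_n - H\| \to 0$ in probability. Moreover, $\MP(\|\CB - g\| < \de) > 0$ for every $\de > 0$ and every bounded continuous $g$ with $g(0) = 0$.
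\end{lemma}

\begin{proof}
Donsker's theorem gives a coupling with locally uniform convergence, and a direct computation gives $\|\ME H_n - \ME H\| \to 0$. Apply Kolmogorov's maximal inequality on the sets $2^iR \le |u| \le 2^{i+1}R$, and sum over $i \ge 0$. For $R \ge 1$ and large $n$, we get
$$
\MP\Bigl(\sup_{|u| \ge R}\frac{|H_n(u) - \ME H_n(u)|}{|u|} > \de\Bigr) \le \frac{C}{\de^2R},
$$
with an absolute constant $C$. The same holds for $H$. This proves the first statement.

For the second, take $R$ large. With positive probability, $|\CB - g| < \de/2$ on $[-R,R]$. Independently of this, with positive probability $|\CB(\pm u) - \CB(\pm R)| < \de u/4$ for all $u \ge R$. If $2\sup|g| + \de/2 < \de R/2$, these two events imply $\|\CB - g\| < \de$.
\end{proof}

\begin{lemma}
\label{lemma:LPP}
Let $b \equiv 0$, and fix $t > 0$ and $x \in \BR$.

(a) For every $C > 0$, the following sequences are bounded above in probability:
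$$
\sup_u\bigl(\CL^{\circ}_n(0,0;u,t) + C|u|\bigr),\qquad \sup_u\bigl(\CL^{\circ}_n(u,0;x,t) + C|u|\bigr).
$$

(b) In the notation of Section~\ref{sec:upper}, $\zeta_n^{\pm} \Ra \zeta^{\pm}$.
\end{lemma}

\begin{proof}
For $b \equiv 0$, no particle is affected by those above it. A force $\la$ on the bottom particle amounts to adding the drift $\la$ to its Brownian motion in~\eqref{eq:LPP}.

(a) Consider the systems $Y^{\la,\mu}$ on $[-1,\infty)$, with all initial gaps built from one sequence of standard exponentials. In~\eqref{eq:LPP}, the terms with $i \le 0$ do not depend on $\mu$, and those with $i \ge 1$ do not depend on $\la$. Thus, with $\de := n^{-1/3}$,
$$
W^{\circ}_k \le Y_k^{\la,\la} \le Y_k^{\la,\la+\de}\vee Y_k^{\la-\de,\la},\quad k \ge 0.
$$
Take $\la = 1 \pm \ka n^{-1/3}$ with $\ka > C + 1$, the rank $j = \lfloor nt\rfloor$, and the time $nt$. By~\eqref{eq:reversal} with $\psi \equiv 1$, the expectations of $\exp(\de\eta^{\la,\la+\de})$ and $\exp(\de\eta^{\la-\de,\la})$ are bounded in $n$. Hence $n^{-1/3}(Y_j^{\la,\la}(nt) - j - nt)$ is bounded above in probability.

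By Lemma~\ref{lemma:reversal} (a), the gaps of $Y^{\la,\la}(nt)$ are independent $\mathrm{Exp}(\la)$ variables, so Lemma~\ref{lemma:walk} applies to the profile seen from rank $j$. Use the plus sign for $u \ge 0$ and the minus sign for $u \le 0$. This bounds the first supremum.

Reversing time and the order of the Brownian motions in~\eqref{eq:LPP}, we see that for $b \equiv 0$ the families $(W^i_j(0,nt))_{i \le j}$ and $(W_{j-i}(nt))_{i \le j}$ have the same law, for any $j$. This bounds the second supremum.

(b) Without the force, $\zeta_n^{\pm}$ would be the supremum of $H_n^{\pm}(u) + \CL_n^{\circ}(u,0;x,t)$ over all $u$ with $k_n(u,0) \ge -D$. The force changes only the term of rank $-D$, and by at most $2tn^{2/3}$. For large $n$, this is less than the corresponding $|u|$, because $D \ge n^2$. By (a) and Lemma~\ref{lemma:walk}, the supremum is attained in $[-R,R]$ with probability tending to one as $n \to \infty$ and then $R \to \infty$. On $[-R,R]$, apply Proposition~\ref{prop:DOV}.
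\end{proof}

\end{document}
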